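\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\mom}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{\bf\Large Nevanlinna's conjecture on zeros and poles\\ for meromorphic functions of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Meromorphic functions $f$ of non-integer order $\rho$ are considered. Nevanlinna conjectured in 1929 that the upper limit of $(N(r,f,0)+N(r,f,\infty))/T(r,f)$ is smallest for the Lindel\"of function, and Edrei and Fuchs proved this for $\rho<1$. We prove the conjecture for every $\rho$ larger than an absolute constant. Nothing is assumed about the location of the zeros and poles, the regularity of growth, or the fractional part of $\rho$. The order may be replaced by any finite number between the lower order and the order that exceeds the same constant. Sharp bounds for deficiencies follow, in particular for solutions of linear differential equations.
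\end{abstract}

\section{Introduction}

For a transcendental meromorphic function $f$ in the plane, put
$$
N(r)=N(r,f,0)+N(r,f,\infty),\qquad
\mathcal K(f)=\limsup_{r\to\infty}\frac{N(r)}{T(r,f)}.
$$
Let $L_\rho$ be the Lindel\"of function, the canonical product with zeros $-n^{1/\rho}$, $n\ge1$. With $q=\lfloor\rho\rfloor$, it is classical that $\mathcal K(L_\rho)$ equals
$$
k(\rho)=\begin{cases}
|\sin\pi\rho|/(q+|\sin\pi\rho|),& q\le\rho\le q+1/2,\\
|\sin\pi\rho|/(q+1),& q+1/2\le\rho\le q+1.
\end{cases}
$$
Gundersen, Heittokangas and Wen \cite{GHW} showed that, for $\rho>1/2$, the function $L_\rho$ solves an equation
\begin{equation}\label{ode}
f''+A(z)f'+B(z)f=0
\end{equation}
with entire coefficients of order at most $\rho$. This gives a solution of order $\rho$ whose Nevanlinna deficiency at $0$ is $1-k(\rho)$. Whether a larger deficiency is possible is part of a problem of Nevanlinna \cite{Nev}:
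\begin{quote}
\emph{Does every meromorphic function of order $\rho$ satisfy $\mathcal K(f)\ge k(\rho)$?}
\end{quote}

Edrei and Fuchs \cite{EF} gave an affirmative answer for $\rho<1$. Hellerstein and Williamson \cite{HW} did so for entire functions with zeros on one ray. Miles and Shea \cite{MS1,MS2} solved the corresponding problem for the $L^2$ mean of $\log|f|$, which gives a non-sharp bound for $\mathcal K(f)$. Miles \cite{Miles} proved the conjecture for $\rho$ slightly larger than $1$ under the hypothesis $N(r)\sim cr^\rho$. The problem for $\rho>1$ is recorded as open, even for entire functions, in \cite{EL} and \cite[Problems 1.7 and 1.8]{HL}. The following result solves it for all large orders.

\begin{theorem}\label{main}
There is an absolute constant $\rho_0$ with the following property. If $f$ is meromorphic, and if $\rho\in[\rho_0,\infty)$ lies in the closed interval between the lower order and the order of $f$, then $\mathcal K(f)\ge k(\rho)$.
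\end{theorem}

The function $L_\rho$ shows that Theorem~\ref{main} is sharp for each $\rho$. We have not computed $\rho_0$, and the range $1<\rho<\rho_0$ is not settled here.

\begin{corollary}\label{cor}
Let $f$ be meromorphic of finite order $\rho\ge\rho_0$. Then the sum of any two deficiencies of $f$ is at most $2-k(\rho)$. If $f$ is entire, then $\sum_{c\in\mathbb C}\delta(c,f)\le1-k(\rho)$. In particular, the solution of \eqref{ode} found in \cite{GHW} has the largest deficiency at $0$ that is possible for its order.
\end{corollary}

Like \cite{MS1,MS2}, we use Fourier series and P\'olya peaks. As in \cite{HW}, the function $\log|f|$ is tested against the sign of the extremal function. However, we do not estimate $T(r,f)$ at a single peak. We average over $\log r$, and on each circle we compare $f$ with a Lindel\"of function directed at a nearby zero or pole. A change of this direction causes a loss in the linear part of the comparison and a gain in the nonlinear part. The task is to show that the loss is the larger one on average. The delicate case is that of $\rho$ near a half-integer, with zeros and poles alternating between rays about $\pi/\rho$ apart.

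Section~\ref{cyl} states an inequality for potentials, Theorem~\ref{pot}. Sections~\ref{circle} and~\ref{lattice} contain explicit inequalities, whose decimal constants are values of elementary functions or of one-dimensional integrals. After preparations in Section~\ref{prep}, we prove Theorem~\ref{pot} in Section~\ref{proofpot} and Theorem~\ref{main} in Section~\ref{proofmain}.

\section{Potentials on a cylinder}\label{cyl}

As $k$ vanishes at the positive integers, we may write
$$
\rho=m+b/\pi,\quad m\in\mathbb N,\quad 0<|b|\le\pi/2,\qquad \beta=|\sin b|,\quad \ell=2\pi\rho .
$$
Let $\T=\R/\ell\Z$. We put $\hat w(x)=\int_\T we^{-ixy}dy$ for $x\in\rho^{-1}\Z$, and $\hat w(\xi)=\int_\R we^{-i\xi s}ds$ for functions on $\R$. Sums over $x$ are taken in $\rho^{-1}\Z$, and $\zeta=1+i\xi$. An element $g=(\phi,\iota)$ of the group $G=\T\times\{\pm1\}$ acts by $(gw)(y)=\iota w(y-\phi)$. This multiplies $\hat w(x)$ by $\chi_x(g)=\iota e^{-ix\phi}$.

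With $E_q$ the Weierstrass primary factor of genus $q$, let
$$
K(s,y)=\frac{\sin b}{\pi}\,e^{-s}\log\big|E_q\big(e^{(s+iy)/\rho}\big)\big|.
$$
Its Fourier coefficients in $y$ are
\begin{equation}\label{Kx}
\frac{K_x(s)}{\sin b}=\begin{cases}2x^{-1}\sinh(xs)e^{-s}1_{s>0},&|x|<1,\\ -|x|^{-1}e^{-s-|xs|},&|x|>1,\end{cases}
\qquad \hat K_x(\xi)=\frac{2\sin b}{\zeta^2-x^2}.
\end{equation}
The Lindel\"of profile $u_0=\int_\R K(s,\cdot)\,ds$ equals $\cos(y-b)$ on $[0,\ell]$. Put
$$
h=\operatorname{sign}u_0,\qquad \Lambda=\|u_0\|_1=4m+2\sin b=2\beta\big(2/k(\rho)-1\big).
$$
Since $h(y+\pi/2)+h(y-\pi/2)=2\operatorname{sign}(b)1_{[-|b|,|b|]}$, we have
\begin{equation}\label{hhat}
\hat h(x)=\frac{2\sin bx}{x\cos(\pi x/2)}
\end{equation}
unless $x$ is an odd integer. We use \eqref{Kx} and \eqref{hhat} for real $x$ as well.

Let $\mu\ne0$ be a finite positive combination of point masses on $\R\times G$, and let $\bar\mu$ be its projection to $\R$. The sign $\iota$ distinguishes zeros from poles. Define
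\begin{equation}\label{un}
u(t)=\int gK(t-s,\cdot)\,d\mu(s,g),\qquad n(t)=\int(t-s)_+e^{s-t}\,d\bar\mu(s).
\end{equation}

\begin{theorem}\label{pot}
There is an absolute constant $\rho_0$ such that the following holds for non-integer $\rho\ge\rho_0$ and $\Lambda'>\Lambda$. If $\mathcal R>0$, $|\mathcal R'|\le\mathcal R$ and
$$
\Lambda' n(t)\le\|u(t)\|_{L^1(\T)}+\mathcal R(t),\qquad t\in\R,
$$
then $\|n\|_2\le C(\rho,\Lambda')\|\mathcal R\|_2$.
\end{theorem}

In Sections~\ref{circle}--\ref{proofpot}, the constants in $\lesssim$ and $O(\cdot)$ are absolute unless subscripts show otherwise. The symbol $o(1)$ refers to $\rho\to\infty$ with the auxiliary parameters fixed, uniformly in $b$ and $\mu$.

\section{An inequality on one circle}\label{circle}

In this section $\sigma=\sqrt2$, $c=11/8$, and $\E(v)=\int(v'^2+2v^2)$, taken over the interval on which $v$ is defined.

\begin{lemma}\label{interval}
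Let $0\le X\le\pi/2$, $\gamma_1=\frac2{15}e^{-2\sigma X}\cos X$ and $\gamma_2=\frac2{15}\cos X-\gamma_1$. For non-negative $H^1$ functions $v$, defined on $[-X,\pi/2]$ and $[-\pi/2,X]$ respectively,
\begin{align}
4c\int_0^{\pi/2}(v-\sin y)_+&\le\E(v)+4c\gamma_1v(-X),\label{A}\\
4c\int_0^{X}(v-\sin y)_+&\le\E(v)+4c\gamma_2v(X).\label{B}
\end{align}
\end{lemma}

\begin{proof}
In both parts, $E$ is the subset of the interval of integration where $v>\sin y$.

(1) Let $\psi(y)=\cosh\sigma(\pi/2-y)/\cosh(\sigma\pi/2)$ and $R=-\psi'(0)=1.3813\ldots>c$. The Green function of $\E$ on $[0,\pi/2]$, with a Dirichlet condition at $0$, is $\mathcal G(y,y')=\sigma^{-1}\sinh(\sigma y)\psi(y')$ for $y\le y'$. Put $p=v(0)$. Maximizing over $v-p\psi$ gives
$$
4c\int_0^{\pi/2}(v-\sin y)_+-\E(v|_{[0,\pi/2]})\le-Rp^2+4c\Big(\int_E(p\psi-\sin y)+c\iint_{E\times E}\mathcal G\Big).
$$
Define $y_0=0.9312\ldots$ by $\cosh\sigma y_0=2$. In the double integral, assign a pair to its larger point if the smaller point is below $y_0$, and share it equally otherwise. The last bracket is then at most $J(p)=\int_0^{\pi/2}(p\psi-W)_+$, where
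$$
W=\sin y-c\psi(y)(\cosh\sigma y-1)\ \text{ on }[0,y_0],\qquad W=\sin y-c/2\ \text{ on }(y_0,\pi/2].
$$
We claim that
\begin{equation}\label{J}
J(p)\le p^2/2-0.13p^3\quad(p\le1),\qquad J(p)\le p^2/4+0.12p\quad(p\ge1).
\end{equation}

The function $1/\psi-1-cy-0.9y^2$ is first convex and then concave, because $(1/\psi)''=2/\psi-4\psi(\pi/2)^2/\psi^3$. It vanishes at $0$ with positive slope and is positive at $y_0$, so it is non-negative on $[0,y_0]$. There we also have $\sin y\ge y-y^3/6$ and $\cosh\sigma y-1\le y^2+0.18y^4$, and hence $W\ge y\psi$. For $p\le1$, the part of $J$ coming from $[0,y_0]$ is therefore at most
$$
\int_0^p(p-y)\psi=\tfrac12(\psi(p)-1+Rp)\le\tfrac12p^2-0.23p^3+\tfrac1{12}p^4-0.017p^5 .
$$
The remaining part is convex in $p$, vanishes for $p\le0.37$, and equals $0.0236\ldots$ at $p=1$. On $[0.37,1]$ it is thus at most
$$
0.038(p-0.37)\le0.0264p^2\le(0.1-p/12+0.017p^2)p^3 .
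$$
This proves the first bound in \eqref{J}. The second follows from $J(1)<0.361$ and $J'\le\int\psi<0.691$.

For $X=\pi/2$, the energy on $[-X,0]$ is at least $Rp^2$, and \eqref{A} follows from $J(p)\le p^2/2$. Otherwise put $d=1-\tanh(\sigma X)/\tanh(\sigma\pi/2)\in(0,1]$. For $\gamma\ge0$, minimization on $[-X,0]$ gives
$$
\E(v|_{[-X,0]})+4c\gamma\cosh(\sigma X)v(-X)\ge(1-d)Rp^2+4c\big(\gamma p-\gamma^2/(2d)\big),
$$
where we used $\sinh\sigma X\cosh\sigma X\le1/(2d)$. Any $\gamma\le\frac2{15}d^2$ is allowed, since $\frac2{15}d^2\cosh\sigma X\le\gamma_1$. Indeed, this says that
$$
\big((1-e^{-\sigma(\pi-2X)})/(1-e^{-\sigma\pi})\big)^2\le\cos X\cosh\sigma X .
$$
For $X\le1.2$ the right side is at least $1$, and for $X\ge1.2$ the two sides are separated by $2(\pi/2-X)$.

It remains to find such a $\gamma$ with $J(p)\le\frac{2-d}4p^2+\gamma p-\gamma^2/(2d)$. If $p\le4d/9$, take $\gamma=0.3dp$. Otherwise take $\gamma=\frac2{15}d^2$. For $p\le1$, the required inequality follows from \eqref{J} and
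$$
0.13t^3-\tfrac14t^2+\tfrac2{15}t-\tfrac2{225}>0,\qquad t=p/d\ge4/9 .
$$
For $p\ge1$ it follows from \eqref{J} and the case $p=1$, after division by $p$. This proves \eqref{A}.

(2) We may assume $X<\pi/2$. Put $\alpha=e^{-\sigma\pi}$, $Y=e^{\sigma X}$, $\varphi=e^{\sigma y}+\alpha e^{-\sigma y}$ and $\Phi=\int_E\varphi$. The Neumann Green function on $[-\pi/2,X]$ is
$$
(2\sigma)^{-1}\varphi(y)\big(e^{-\sigma y'}+\varphi(y')/(Y^2-\alpha)\big),\qquad y\le y'.
$$
Maximizing over $v$, we see that \eqref{B} holds if, for some $\gamma\in[0,\gamma_2]$,
$$
Q_\gamma(\Phi):=\frac{\Phi^2-4\gamma Y\Phi+2\gamma^2(Y^2+\alpha)}{Y^2-\alpha}\le S(E),
$$
where
$$
S(E):=\frac{2\sigma}c\int_E\sin y-\iint_{E\times E}\varphi(y\wedge y')e^{-\sigma(y\vee y')} .
$$
We have two lower bounds for $S(E)$:
\begin{equation}\label{SE}
S(E)\ge\alpha'\Phi^2,\qquad S(E)\ge0.085\Phi-0.02,
\end{equation}
where $\alpha'=\alpha/(1-\alpha^2)=0.01176\ldots$. The first is \eqref{A} for $X=\pi/2$, applied to $2c$ times the Green potential of $1_E$. For the second, assign each pair to its larger point. This gives $S(E)-0.085\Phi\ge\int_E\Sigma$, with
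$$
\Sigma=\tfrac{2\sigma}c\sin y-\sigma(1-e^{-\sigma y})(1+\alpha e^{-\sigma y})-0.085\varphi .
$$
Here $\Sigma''$ decreases and $\Sigma(0)<0<\Sigma(\pi/2)$. So $\Sigma$ has a single zero $0.331\ldots$ in $[0,\pi/2]$, and $\int\Sigma_-=0.0195\ldots<0.02$.

Let $\Phi_*$ be the larger root of $Q_{\gamma_2}(\Phi)=\alpha'\Phi^2$. If $\Phi\le\Phi_*$, then $\gamma=\gamma_2\Phi/\Phi_*$ works, by the first bound in \eqref{SE}. The quadratic formula gives
$$
\Phi_*\ge\frac{0.45\,(Y-1/Y)\cos X}{\min\{1,\,2.84(\pi/2-X)\}} .
$$
If $X\le1/4$, this is at least $0.716(Y-1)\ge\Phi_X:=\int_0^X\varphi$, and we are done. If $X\ge1/4$, it exceeds $1/4$, as one sees by considering $X\le0.65$ and $X\ge0.65$ separately.

Now $\alpha'\Phi^2\le0.085\Phi-0.02$ on $[1/4,6]$, while $\Phi_X<6$ and $Q_{\gamma_2}$ is convex. Hence the second bound in \eqref{SE} covers $\Phi_*\le\Phi\le\Phi_X$, provided that
$$
\Delta(X):=0.085\Phi_X-0.02-Q_{\gamma_2}(\Phi_X)\ge0,\qquad 1/4\le X\le\pi/2 .
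$$
Here $\Phi_X=(Y-1)(1+\alpha/Y)/\sigma$, and evaluation gives
$$
\begin{array}{c|cccccccc}
X&0.25&0.4&0.6&0.8&1&1.2&1.4&\pi/2\\ \hline
\Delta(X)>&0.007&0.019&0.025&0.021&0.015&0.017&0.036&0.07
\end{array}
$$
On this range $\Delta''<2$: the term $0.085\Phi_X$ contributes less than $1.11$, and the last term less than $0.8$. So between two nodes at distance $d$, the function $\Delta$ lies at most $d^2/4$ below its chord. Thus $\Delta>0$.
\end{proof}

For real functions on $\T$, put
$$
Q(w)=\frac4{11}\int_\T(w'^2+2w^2),\qquad |r|_*^2=\int_\T\sup_{|y'-y|\le1}|r(y')|^2\,dy\lesssim\|r\|_{H^1}^2 .
$$

\begin{lemma}\label{static}
There is a function $\gamma(v)=\gamma_+v_++\gamma_-v_-$, with $\gamma_\pm\ge0$ and $\gamma_++\gamma_-\le\frac8{15}\beta$, such that for $a>0$, $0<\eps<1$, $z\in\R$ and $w\in H^1(\T)$,
\begin{multline*}
a\|au_0+w+r\|_1\le\Lambda a^2+a\langle h,w+r\rangle+(1+\eps)Q(w)\\
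+a\gamma(w(0)-z)+O(\eps^{-1})\big(|r|_*^2+z^2\big).
\end{multline*}
\end{lemma}

\begin{proof}
Let $\Gamma_a(w)=\|au_0+w\|_1-\langle h,au_0+w\rangle=2\int(-hw-a|u_0|)_+$. We first show that
\begin{equation}\label{Gam}
a\Gamma_a(w)\le Q(w)+a\gamma(w(0)).
\end{equation}
Assume $a=1$, and cut $[0,\ell]$ at the points where $|u_0|=1$. On the two sides of a zero of $u_0$, the integrand involves only $w_+$ and only $w_-$, respectively. Also $\E(w)=\E(w_+)+\E(w_-)$. Thus \eqref{A} with $X=\pi/2$ handles the interior intervals.

If $b<0$, the two end intervals are handled by \eqref{A} and \eqref{B} with $X=\pi/2-|b|$. This gives $\gamma_++\gamma_-=4(\gamma_1+\gamma_2)=\frac8{15}\beta$. If $b>0$, stretch $[0,b]$ linearly onto $[0,\pi/2]$, which carries $u_0$ to a function at least $\sin y$, and use \eqref{A} with $X=0$. The other end is symmetric. This gives $\gamma_+=0$ and $\gamma_-=\frac8{15}\cdot\frac{2b}\pi\le\frac8{15}\beta$. So \eqref{Gam} holds.

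Next, $\Gamma_{a+a'}(w+w')\le\Gamma_a(w)+\Gamma_{a'}(w')$. Moreover $a\Gamma_a(r)\lesssim|r|_*^2$, because $\{|u_0|<t\}$ meets each unit interval in a set of measure $O(t)$. Move $z$ times a fixed bump function, equal to $1$ at $0$, from $w$ to $r$, and split $a$ as $(1-\eps/4)a+\eps a/4$. The assertion follows.
\end{proof}

\section{Lattice sums}\label{lattice}

Fix $\vartheta\in[0,1]$, and put
\begin{equation}\label{Mx}
A_x=\hat K_x(\xi)-\hat K_x(0),\qquad M_x=(\hat h(x)+\vartheta\sin b)\re A_x+\tfrac4{11}(x^2+2)|A_x|^2 .
\end{equation}
For a function $W$ on $\R$, write $\overline W=W*(e^{-s}1_{s>0})$ and $W^*=\frac18W+\frac78\overline W$. For $0\le x<1$ and $\nu_l=|1-x+2l|$, let
$$
W_x(s)=\frac2{\pi^2}\sum_{l\in\Z}\frac{e^{-\nu_l|s|}}{\nu_l},\qquad B_x(\xi)=\int(1-\cos\xi s)W_x^*(s)\,ds .
$$
With $\mathsf c=\cos(\pi x/2)$ and $\mathsf s=\sinh(\pi\xi/2)$, summation gives
\begin{equation}\label{Bx}
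B_x=\frac1{\mathsf c^2}-\Big(1+\frac{\xi^2}8\Big)Z\ge\frac{4\xi^2}{\pi^2\nu_0^2(\nu_0^2+\xi^2)},\quad
Z=\frac{\sinh\pi\xi}{\pi\xi(1+\xi^2)(\mathsf c^2+\mathsf s^2)} .
\end{equation}

\begin{lemma}\label{sums}
For $0\le x<1$ we have $\sum_{l\in\Z}M_{x+2l}\le-\frac{\pi^2}{11}\beta^2B_x$.
\end{lemma}

\begin{proof}
Put $x_l=x+2l$ and $\Omega=2\mathsf s/(\pi\xi)\ge1+0.411\xi^2$. The partial fraction expansions of the cotangent and cosecant give
\begin{equation}\label{pf}
\sum_l\frac1{\zeta^2-x_l^2}=-\frac{\pi^2}4i\xi\bar\zeta Z,\qquad
\sum_l\frac{(-1)^l\cos x_ly}{\zeta^2-x_l^2}=\frac{\pi\mathsf c\cosh(\pi\xi/2)\cos\zeta y}{2\zeta(\mathsf c^2+\mathsf s^2)}
\end{equation}
for $|y|\le\pi/2$. For the second formula, note that the sum is an even solution of $v''+\zeta^2v=0$ on this interval, and evaluate it at $0$. By the first formula, the terms containing $\vartheta$ have a non-positive sum.

Since $\hat h(x_l)=2(-1)^l\mathsf c^{-1}\int_0^b\cos x_ly\,dy$, the second formula gives
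$$
-\sum_l\hat h(x_l)\re A_{x_l}=2\pi\beta^2\Big(\frac1{\mathsf c^2}-\frac Z\Omega\cdot\frac{(1-\xi^2)\cosh b\xi+2\xi\cot b\sinh b\xi}{1+\xi^2}\Big).
$$
The last fraction is at most $1$. Indeed, by $b\cot b\le1-b^2/3$, the coefficient of $\xi^2$ in its numerator is at most $1$ and all higher coefficients are non-positive. As $\pi<22/7$ and $Z/\Omega\le\mathsf c^{-2}$, the left side is at least $\frac7{11}\pi^2\beta^2(\mathsf c^{-2}-Z/\Omega)$.

Expanding $|A_{x_l}|^2$ in partial fractions in $x_l^2$ and using the first formula in \eqref{pf}, we get
\begin{align*}
\sum_l|A_{x_l}|^2&=\frac{\pi^2\beta^2}2\Big(\frac1{\mathsf c^2}-\frac{4-5\xi^2}{4+\xi^2}Z\Big),&
\sum_l(1-x_l^2)|A_{x_l}|^2&=\frac{3\pi^2\beta^2}2\xi^2Z .
\end{align*}
Therefore
$$
\sum_lM_{x_l}\le-\frac{\pi^2\beta^2}{11}\Big(\frac1{\mathsf c^2}-Z\Big(\frac7\Omega-6+\frac{6\xi^2(2-\xi^2)}{4+\xi^2}\Big)\Big).
$$
The assertion follows from
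$$
7\Big(1-\frac1\Omega\Big)+\frac{\xi^2}8\ge\frac{3\xi^2}{1+0.411\xi^2}\ge\frac{6\xi^2(2-\xi^2)}{4+\xi^2}.\qedhere
$$
\end{proof}

The margin in Lemma~\ref{sums} has to pay for the term $\gamma$ in Lemma~\ref{static}. For integers $j\ne0$, put $d_j(x)=1-(-1)^j\cos\pi jx$ and
\begin{equation}\label{Lk}
\begin{split}
L_j(s)&=\pi^2\int_0^1W_x(s)d_j(x)\,dx=\log\Big(1+\frac{\pi^2j^2}{s^2}\Big),\\
\kappa_j(s)&=\frac1{2\pi}\int_\R\frac{K_x(s)}{\sin b}d_j(x)\,dx=\frac{\overline{L_j}(s)-L_j(s)}{2\pi}.
\end{split}
\end{equation}
The last equality follows on taking Fourier transforms, from \eqref{pf} and $\hat L_j(\xi)=2\pi(1-e^{-\pi|j\xi|})/|\xi|$.

\begin{lemma}\label{line}
There is $\Theta\in L^1(\R)$, with $\Theta(s)\gtrsim s^{-2}$ for large $|s|$, such that
$$
(\kappa_j)_+\le\frac{L_j^*}{6\pi}-\Theta\quad(j\ne0),\qquad\int(1-\cos\xi s)\Theta(s)\,ds\ge0\quad(\xi\in\R).
$$
\end{lemma}

\begin{proof}
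By the signs in \eqref{Kx},
$$
(\kappa_1)_+\le\kappa^0:=\frac2\pi e^{-s}1_{s>0}\int_0^1\frac{\sinh xs}x(1+\cos\pi x)\,dx=O(|s|^{-3}).
$$
Put $\Theta=L_1^*/(6\pi)-\kappa^0$. The function $V=L_j-L_1=\int_\pi^{\pi|j|}2t(s^2+t^2)^{-1}dt$ satisfies $|V'|\le V/\pi$. Hence $\overline V-V=-\overline{V'}\le\overline V/\pi$, and so $V^*\ge(\pi-\frac18)(\overline V-V)_+\ge3(\overline V-V)_+$. This gives the first assertion.

Let $\xi>0$, $v=1/(1+\xi^2)$, $H=(1-e^{-\pi\xi})/(\pi\xi)$ and $m_k=\int_0^1x^{2k}(1+\cos\pi x)\,dx$. On expanding $\sinh xs$, the second assertion becomes
\begin{equation}\label{base}
\sum_{k\ge0}m_k\big(1-\re\zeta^{-2k-2}\big)\le\frac{\pi^2}6\Big(1-H\,\frac{1+7v}8\Big).
\end{equation}
Here $m_0=1$, $\sum_{k\ge1}m_k=0.218\ldots$ and $\sum_{k\ge1}(2k+2)m_k=1.44\ldots$.

Suppose that $\xi\le0.3$. Since $1-\cos t\le\frac34|t|$, and $\zeta^{-p}$ is the transform of a gamma density with mean $p$, we have $1-\re\zeta^{-p}\le\frac34p\xi$. So the left side of \eqref{base} is at most $3\xi^2+1.1\xi$. The right side equals $\frac{\pi^2}6(1-H+\frac78Hv\xi^2)$, which is at least $1.93\xi+0.85\xi^2$ by the concavity of $1-H$. Thus \eqref{base} holds.

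For $\xi\ge0.3$, the left side is at most $1+v-2v^2+0.22(1+v^2)$. So it suffices that
$$
1.645H(1+7v)/8\le0.4249-v+1.78v^2 .
$$
As $H/v$ is log-convex on $[0,1]$, we have $H\le0.706v$ on $[0.3,0.4]$, where $v>0.86$, and $H\le0.67v$ on $[0.4,1]$. Also $H\le0.305$ for $\xi\ge1$. Each of these three bounds leaves a valid quadratic inequality in $v$.
\end{proof}

\section{Preparations for the proof of Theorem~\ref{pot}}\label{prep}

Let $0<\lambda\le1/4$ and $a=\frac\lambda2e^{-\lambda|\cdot|}*\bar\mu$. Then $|a'|\le\lambda a$ and $n+|n'|\lesssim a/\lambda$. The measures $a\,dt$ and $\bar\mu$ have the same total mass. Matching them monotonically, we find a non-decreasing function $s(t)$ and a step function $g_t\in G$ such that $\mu$ is the image of $a\,dt$ under $t\mapsto(s(t),g_t)$.

Put $v_x(t)=a(t)\chi_x(g_t)$, $d\omega_x=|\hat v_x(\xi)|^2d\xi/(2\pi)$ and $x_0=m/\rho$. The variation of $g_t$ will be measured by
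$$
\D=\frac{\beta^2}\rho\sum_{0\le x\le2}\int\frac{\xi^2\,d\omega_x}{(1-x)^2((1-x)^2+\xi^2)},\qquad
[x]=\int\frac{\xi^2\,d\omega_x}{1+\xi^2},\qquad P=[x_0].
$$
Since $1-x_0=b/(\pi\rho)$,
\begin{equation}\label{PD}
P\le\int\frac{\xi^2\,d\omega_{x_0}}{(1-x_0)^2+\xi^2}\lesssim\frac\D\rho,\qquad
\frac{\beta^2}\rho\sum_{0\le x\le x_0}\frac{[x]}{(1-x)^2}\le\D .
\end{equation}

We need some further notation. Let
$$
D_x=1-\re\chi_x,\qquad \bar D=\frac1m\sum_{0\le x<x_0}D_x,\qquad \mom W=\int|W(s)|(1+s^2)\,ds,
$$
and for a function $W$ on $\R\times G$ let
$$
\pair W=\iint W(s,g_{t-s}/g_t)\,a(t)a(t-s)\,ds\,dt .
$$
The function $\Delta_x(s)=\frac12\|v_x(\cdot-s)-v_x\|_2^2=\int(1-\cos\xi s)\,d\omega_x$ satisfies
\begin{equation}\label{Del}
\Delta_x(s)=\tfrac12\|a(\cdot-s)-a\|_2^2+\int D_x(g_{t-s}/g_t)a(t)a(t-s)\,dt\lesssim(1+s^2)[x].
\end{equation}

For each $x$, let $x'\in[0,x_0]$ be defined by $x\equiv\pm x'\pmod{2x_0}$. Since $\chi_{x+2x_0}=\chi_x\chi_{x_0}^2$, it follows from \eqref{Del} that $|\Delta_x^{1/2}-\Delta_{x'}^{1/2}|\lesssim(1+|x|)\Delta_{x_0}^{1/2}$. Hence
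\begin{equation}\label{fold}
\begin{gathered}
{}[x]\lesssim[x']+(1+x^2)P,\\
|\Delta_x(s)-\Delta_{x'}(s)|\lesssim(1+s^2)\big(\rho^{-1/2}[x']+\rho^{1/2}(1+x^2)P\big).
\end{gathered}
\end{equation}
The function $h(y)+h(y+\pi/x_0)$ vanishes outside a set of measure $O(\beta)$. Together with $|\hat h|\le\ell$, used when $x'=x_0$, this gives
\begin{equation}\label{hb}
|\hat h(x)|\lesssim\beta/|1-x'|,\qquad\text{and we note that}\qquad \frac1\rho\sum_{0\le x\le2}\frac\beta{|1-x|}\lesssim\log\rho .
\end{equation}

The kernel of $\chi_{x_0}$ consists of the $2m$ elements $\mathbf e_j=(\pi j/x_0,(-1)^j)$. Every $g\in G$ can be written as
\begin{equation}\label{dec}
g=\mathbf e_j\cdot(\phi,1),\qquad|j|\le m,\quad|\phi|\le\pi/x_0,\quad\phi^2\asymp D_{x_0}(g).
\end{equation}
For $j\ne0$ we have $D_x(\mathbf e_j)=d_j(x/x_0)$ and $\bar D(\mathbf e_j)=1+O(1/m)$. The function $\bar D^{1/2}$ is subadditive on $G$, and $\bar D(\phi,1)\le\phi^2$.

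Next we separate the logarithmic singularity. Let $0<\eta\le1/10$, and dilate a fixed smooth radial probability density so that it is supported in the disc of radius $\eta$. Let $e^sK^\flat$ be its convolution with $e^sK$, and put $K^\sharp=K-K^\flat$. Then
$$
K^\sharp(s,y)=\frac{\sin b}\pi e^{-s}\Psi(s+iy),
$$
where $\Psi(z)\le0$ is a non-decreasing function of $|z|/\eta$ that vanishes for $|z|\ge\eta$, and $\Psi-\log|z|$ is smooth. Each $K_x^\flat$ is the convolution of $K_x$ with a real function supported in $[-\eta,\eta]$ and having $L^1$ norm $O((1+\eta|x|)^{-5})$. Consequently,
\begin{equation}\label{Kb}
\begin{gathered}
\mom{K_x^\sharp}\lesssim\beta\min\{\eta^2,x^{-2}\},\qquad
\mom{K_x^\flat}\lesssim\beta x^{-2}(1+\eta|x|)^{-5}\quad(|x|\ge2),\\
|K_x^\flat(s)|\lesssim\beta e^{-|1-|x||\,|s|/2}\quad(|x|\le2).
\end{gathered}
\end{equation}
Define
\begin{gather*}
w_t=\int\big(a(t-s)\,(g_{t-s}/g_t)K^\flat(s,\cdot)-a(t)K^\flat(s,\cdot)\big)\,ds,\\
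z_t=\int K^\flat(s,0)\big(a(t-s)-a(t)\big)\,ds,\qquad
\kappa(s,g)=\frac1{\ell\sin b}\sum_xK_x^\flat(s)D_x(g).
\end{gather*}
Then
\begin{equation}\label{w0}
w_t(0)-z_t=-\sin b\int\kappa(s,g_{t-s}/g_t)a(t-s)\,ds .
\end{equation}
Finally, for small $\delta>0$ put
$$
\mathcal L=\frac{\pi^2}\rho\sideset{}{'}\sum_{0\le x<1-\delta}\int B_x\,d\omega_x,
$$
where the prime gives the term $x=0$ the weight $1/2$.

\begin{lemma}\label{corner}
Let $\eps>0$ be small. If $\delta$ and $\eta$ are small enough, and $\rho$ is then large enough, we have $\beta^2\pair{\kappa_+}\le\beta^2\mathcal L/(6\pi)+O(\eps)\D$.
\end{lemma}

\begin{proof}
By \eqref{Del} and \eqref{Kb}, the terms of $\kappa$ with $|1-|x||\le\eps$ contribute $O(\eps)\D$. Let $\kappa^\eps$ be the sum of the other terms. By \eqref{Del}, $\mathcal L\ge\pair{\mathcal W}$, where $\mathcal W=\pi^2\rho^{-1}\sum'_{0\le x<1-\delta}W_x^*D_x$.

Let $\Theta_0$ be the restriction of $\Theta$ to $[-s_0,s_0]$. For large $s_0$,
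\begin{equation}\label{Th0}
\int(1-\cos\xi s)\Theta_0(s)\,ds\ge-\eps\min\{1,\xi^2\}.
\end{equation}
Indeed, for $|\xi|$ below a fixed bound the integral is non-negative, because $\Theta\gtrsim s^{-2}$ at infinity. For the other $\xi$, use Lemma~\ref{line} and $\Theta\in L^1$. By \eqref{PD}, \eqref{Del} and \eqref{Th0}, it suffices to prove the pointwise bound
\begin{equation}\label{star}
\kappa^\eps_+(s,g)\le\frac{\mathcal W(s,g)}{6\pi}+\big(E(s)-\Theta_0(s)\big)\bar D(g)+E'(s)D_{x_0}(g)
\end{equation}
with $\mom E\lesssim\eps$ and $\mom{E'}\lesssim_{\eps,\delta,\eta}1$.

Write $g$ as in \eqref{dec}. If $j=0$, then $D_x(g)\le x^2\phi^2$, and the last term in \eqref{star} suffices. If $j\ne0$, replacing $\phi$ by $0$ changes $\kappa^\eps$, $\mathcal W$ and $\Theta_0\bar D$ by at most $|\phi|E''(s)$, where $\mom{E''}\lesssim_{\eps,\delta,\eta}1$. This is absorbed by means of $|\phi|\le\eps'+\phi^2/\eps'$ with $\eps'$ small. So we may assume that $g=\mathbf e_j$.

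Now $\kappa^\eps$ and $\mathcal W$ are Riemann sums. As $\rho\to\infty$, they approach the corresponding integrals, with errors dominated by a function whose norm $\mom\cdot$ tends to $0$. This is uniform in $|j|\le m$, since summation by parts shows that the oscillating parts are $O(1/|j|)$. By \eqref{Kb}, replacing $K_x^\flat$ by $K_x$ in the integral costs $O(\eta)$ in the same sense.

We are left with showing that
\begin{equation}\label{star2}
(\kappa_j^\eps)_+\le L_j^\delta/(6\pi)-\Theta_0+E,\qquad j\ne0,
\end{equation}
where $\kappa_j^\eps$ and $L_j^\delta$ are the integrals for $\kappa_j$ and $L_j^*$ from \eqref{Lk}, restricted to $|1-|x||>\eps$ and to $x<1-\delta$, respectively. By \eqref{Kx}, $\kappa_j^\eps\le0$ for $s<0$, while
$$
\kappa_j^\eps\le\min\{\kappa_j+O(\eps)e^{-s},\,C_\eps e^{-\eps s/2}\},\qquad s>0 .
$$
Taking $s_0=s_0(\eps)$ large disposes of $|s|>s_0$.

On $[-s_0,s_0]$ we have $L_j^\delta\gtrsim_{s_0}\log\min\{|j|,1/\delta\}-O(1)$, while $(\kappa_j^\eps)_++\Theta_0$ is at most a fixed integrable function. So \eqref{star2} holds there for $|j|>j_0(\eps)$ if $\delta$ is small. For the finitely many other $j$ it follows from Lemma~\ref{line}, because $L_j^\delta\to L_j^*$ in $L^1[-s_0,s_0]$ as $\delta\to0$.
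\end{proof}

\begin{lemma}\label{loss}
There is an absolute constant $c_0>0$ such that, for $\eta$ small enough and $\rho\ge\rho(\eta)$,
$$
\int\big(a\langle h,w_t\rangle+Q(w_t)+a\gamma(w_t(0)-z_t)\big)\,dt\le-c_0\D .
$$
Moreover, $\int Q(w_t)\,dt\lesssim\D$ and $\int z_t^2\,dt=o(1)\D$. These estimates are uniform in $\lambda$.
\end{lemma}

\begin{proof}
By \eqref{Del}, $\frac12\|a(\cdot-s)-a\|_2^2\le\Delta_{x_0}(s)$. Together with \eqref{PD}, \eqref{hb} and \eqref{Kb}, this gives
$$
\Big|\int az_t\,dt\Big|+\int z_t^2\,dt\lesssim\frac{\log^2\rho}\rho\,\D .
$$
Let $\Xi$ be the integral in \eqref{w0}. Since $\Xi_-=\Xi_+-\Xi$, there is a constant $\vartheta\in[0,1]$ such that
$$
\gamma(w_t(0)-z_t)\le\tfrac8{15}\beta^2\Xi_++\vartheta\sin b\,(w_t(0)-z_t).
$$
The Fourier coefficients of $g_tw_t$ are $K_x^\flat*v_x-\hat K_x^\flat(0)v_x$. By Plancherel's theorem, the integral in the lemma is therefore at most
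\begin{equation}\label{total}
\frac1\ell\sum_x\int M_x^\flat\,d\omega_x+\frac8{15}\beta^2\pair{\kappa_+}+o(1)\D,
\end{equation}
where $M_x^\flat$ is defined by \eqref{Mx} with $K^\flat$ in place of $K$. Note that $M_x^\flat$ has the form $\int(1-\cos\xi s)V_x(s)\,ds$, with
\begin{equation}\label{Vx}
\mom{V_x}\lesssim(|\hat h(x)|+\beta)\mom{K_x^\flat}+(1+x^2)\mom{K_x^\flat}^2 .
\end{equation}
We divide the frequencies into three classes.

(1) Suppose that $x'\ge1-\delta$ and $|x|\le2x_0$. Put $\nu=1-|x|$. By \eqref{Kx}, \eqref{hhat} and \eqref{Kb},
$$
M_x^\flat=-\Big(\frac4\pi-\frac{12}{11}+O(\delta)\Big)\frac{\beta^2\xi^2}{\nu^2(\nu^2+\xi^2)} .
$$
For small $\delta$, these terms contribute at most $-c_1\D_0$. Here $c_1>0$ is absolute, and $\D_0$ is the part of $\D$ that comes from this class.

(2) Suppose that $x'\ge1-\delta$ and $|x|>2x_0$. By \eqref{hb}, \eqref{Kb} and \eqref{Vx},
$$
\mom{V_x}\lesssim\beta^2|1-x'|^{-1}x^{-2}(1+\eta|x|)^{-5}.
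$$
By \eqref{PD} and \eqref{fold}, these terms contribute $O(\delta)\D+O_\eta(P\log\rho)$, which is $(O(\delta)+o(1))\D$.

(3) Suppose that $x'<1-\delta$. Now $\mom{V_x}\lesssim_\delta\beta^2(1+x^2)^{-1}(1+\eta|x|)^{-5}$. By \eqref{fold} we may replace $\omega_x$ by $\omega_{x'}$, at the cost $o(1)\D$. Since $x_0\to1$, dominated convergence and \eqref{Kb} give
$$
\sum_lM^\flat_{x'+2lx_0}=\sum_lM_{x'+2l}+\big(O_\delta(\eta)+o(1)\big)\beta^2\min\{1,\xi^2\}.
$$
By Lemma~\ref{sums}, this class contributes at most $-\beta^2\mathcal L/(11\pi)+(O_\delta(\eta)+o(1))\D$.

Lemma~\ref{corner} now shows that \eqref{total} is at most
$$
-c_1\D_0-\Big(\frac1{11}-\frac4{45}\Big)\frac{\beta^2\mathcal L}\pi+\big(O(\eps+\delta)+O_\delta(\eta)+o(1)\big)\D .
$$
Here $1/11>4/45$. By \eqref{Bx} and \eqref{fold}, we have $\D\lesssim\D_0+\beta^2\mathcal L+o(1)\D$. Fixing $\eps$ and then $\delta$ as small absolute constants proves the first assertion. The bound for $\int Q(w_t)\,dt$ follows from the same estimates for the terms $(x^2+2)|A_x^\flat|^2$.
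\end{proof}

Let $\mathcal M$ denote the Hardy--Littlewood maximal operator. We use its $L^p$ boundedness for $p>1$, and the $L^2$ bound for the radial maximal function of an $H^2$ function in a half-plane; see \cite[Chapters I and II]{Garnett}.

\begin{lemma}\label{maxi}
Let $d:\R\to\mathbb C$ be bounded and compactly supported, and let $-1\le\omega\le1$. Then
$$
R(t)=\sup_{y\ne0}\Big|\int\omega(\tau)\log\Big|1-\frac{d(\tau)}{t+iy-\tau}\Big|\,d\tau\Big|
$$
satisfies $\|R\|_2\lesssim\|d\|_2$.
\end{lemma}

\begin{proof}
By symmetry, consider $y>0$ only. With $z=t+iy-\tau$, the logarithm equals $-\re\big(d/(z+i|d|)\big)$ plus an error that is
$$
\lesssim\frac{|d|^2}{|d|^2+(t-\tau)^2}\Big(1+\log^+\frac{|d|}{|t-\tau|}+\log^+\frac{|d|}{|t-\tau-\re d|}\Big).
$$
By H\"older's inequality, the integral of this bound in $t$ against $\varphi\ge0$ is $\lesssim|d(\tau)|(\mathcal M\varphi^{3/2})^{2/3}(\tau)$. So the error has $L^2$ norm $\lesssim\|d\|_2$.

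The function $\int\omega d\,(t+iy-\tau+i|d|)^{-1}d\tau$ is analytic in $t+iy$. Its integral in $t$ against $\varphi\in L^2$ is bounded by the integral of $|d|$ against the radial maximal function of the Cauchy integral of $\varphi$. So its $H^2$ norm is $\lesssim\|d\|_2$, and the radial maximal theorem applies once more.
\end{proof}

\section{Proof of Theorem~\ref{pot}}\label{proofpot}

We will choose small absolute constants $\eps$, $\eta$, $\lambda$, in this order, and then take $\rho$ large. Put
$$
F(t)=\bar\mu((-\infty,t])-\int_{-\infty}^ta=-\lambda^{-2}a'(t).
$$
Taking Fourier transforms, we find that $\|a'\|_2\le\|n'\|_2$, so that $\|F\|_2\lesssim_\lambda\|n'\|_2$. Since $s(t)$ is monotone, $|F(t)|$ is the mass that is transported across the point $t$.

\medskip\noindent\textbf{Choice of the circle.}
We have $\hat n=\zeta^{-2}\hat{\bar\mu}$ and $\hat a=\lambda^2(\lambda^2+\xi^2)^{-1}\hat{\bar\mu}$. The function $\re\zeta^{-2}-\lambda^2/(\lambda^2+\xi^2)$ is non-negative for $|\xi|\le1/2$, and it is always at least $-2\xi^2|\zeta|^{-4}$. Hence
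$$
\int an\ge\|a\|_2^2-8\lambda^2\|n'\|_2^2 .
$$
Put $\theta(t)=\lambda^{3/2}n'(t)/a(t)=O(\lambda^{1/2})$, so that $|\theta|\le1/2$ for small $\lambda$. For almost every $t$ we will apply the hypothesis at a point $t'$ between $t+\theta$ and $t+2\theta$. Since $e^tn(t)$ is convex,
$$
n(t')\ge n(t)+\theta n'(t)-O(\theta^2a/\lambda),
$$
and so $a(t)n(t')\ge an+\frac12\lambda^{3/2}n'^2$ for small $\lambda$. The integral of this lower bound is at least
\begin{equation}\label{lower}
\|a\|_2^2+\tfrac14\lambda^{3/2}\|n'\|_2^2 .
\end{equation}

Define $u^\flat,u^\sharp$ and $u_0^\flat,u_0^\sharp$ by using $K^\flat,K^\sharp$ in place of $K$. Let $\tilde u(t)$ have the Fourier coefficients $(K_x^\flat*v_x)(t)$. Then
$$
u(t')=g_t\big(a(t)u_0+w_t+r^\flat+r^\sharp\big),
$$
where $g_tr^\flat=u^\flat(t')-\tilde u(t)$ and $g_tr^\sharp=u^\sharp(t')-a(t)g_tu_0^\sharp$. We apply Lemma~\ref{static} with $w=w_t$, $z=z_t$ and $r=r^\flat+r^\sharp$. By Lemma~\ref{loss}, we can fix $\eps$ so that the terms not involving $r$ have integral at most
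\begin{equation}\label{upper}
\Lambda\|a\|_2^2-\tfrac12c_0\D .
\end{equation}
From now on $\eps$ is an absolute constant. The bounds below for the terms involving $r$ are integrals of majorants that do not depend on $t'$, so $t'$ need not be chosen measurably.

\medskip\noindent\textbf{Estimate for $r^\flat$.}
Let $\mu_x$ be the projection of $\chi_x\mu$ to $\R$. Then $\mu_x=v_x+J_x'$ with $|J_x|\le|F|$. We also have
$$
\xi^2|\hat K_x|\lesssim\beta,\qquad|\xi\hat K_x|\lesssim\frac{\beta|\xi|}{|\xi|+|1-|x||}.
$$
Put $q(t)=\|\partial_tu^\flat(t)\|_{H^1}$. Using \eqref{PD}, \eqref{fold} and the decay factor $(1+\eta|x|)^{-5}$, we obtain
$$
\int\|u^\flat-\tilde u\|_{H^1}^2\,dt\lesssim_\eta\|F\|_2^2,\qquad\|q\|_2^2\lesssim_\eta\D+\|F\|_2^2 .
$$
Moreover, by \eqref{hb} and the Cauchy--Schwarz inequality,
$$
\Big|\int a\langle g_th,u^\flat-\tilde u\rangle\,dt\Big|\le\frac{\|F\|_2}\ell\sum_x|\hat h(x)|\,\|\xi\hat K_x^\flat\|_{L^2(\omega_x)}\lesssim_\eta\D^{1/2}\|F\|_2 .
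$$
Next, $\|u^\flat(t')-u^\flat(t)\|_{H^1}\lesssim|\theta|\mathcal Mq(t)$. As $\ell\lesssim\Lambda$, this gives
$$
a\|u^\flat(t')-u^\flat(t)\|_1\le\tfrac18\lambda^{3/2}\Lambda n'^2+O(\lambda^{3/2})(\mathcal Mq)^2 .
$$
Altogether, the terms $a\langle h,r^\flat\rangle$ and $O(1)|r^\flat|_*^2$ contribute at most
\begin{equation}\label{flat}
\tfrac18\lambda^{3/2}\Lambda\|n'\|_2^2+O_\eta(\lambda)\D+O_{\eta,\lambda}(1)\|n'\|_2^2 .
\end{equation}

\medskip\noindent\textbf{Estimate for $r^\sharp$.}
Divide $\R$ into unit intervals $I$, and let $I^*$ be the $3$-neighbourhood of $I$. On $I^*$, the function $a$ is comparable to a constant $a_I$. Call $I$ \emph{good} if $|s(\tau)-\tau|\le1$ whenever $\tau$ or $s(\tau)$ lies in $I^*$, and \emph{bad} otherwise. If $t$ lies between $\tau$ and $s(\tau)$, then $|F(t)|\ge|\int_\tau^ta|$. Therefore
\begin{equation}\label{good}
\sum_{I\text{ bad}}a_I^2+\sum_{I\text{ good}}a_I^2\int_{I^*}(s(\tau)-\tau)^2\,d\tau\lesssim\|F\|_2^2 .
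\end{equation}
Indeed, near a bad interval we have $|F|\gtrsim a_I$ on an interval of length $1/2$. For the second sum, integrate $a_I(s(\tau)-\tau)^2\lesssim|\int_\tau^{s(\tau)}|F||$ against $a(\tau)\,d\tau$.

On a bad interval, take $t'=t+\theta$ and remove $r^\sharp$ before applying Lemma~\ref{static}. This costs $a\|r^\sharp\|_1\lesssim_\lambda a_I^2$, and hence $O_\lambda(\|n'\|_2^2)$ in total.

Let $I$ be good. Only $\tau\in I^*$ contribute to $u^\sharp(t')$. Let $P_I$ and $H_I$ be the integrals over $I^*\times I^*$ of $a_I^2D_{x_0}(g_\tau/g_t)$ and $a_I^2\bar D(g_\tau/g_t)$, respectively. By \eqref{PD} and \eqref{Del},
$$
\sum P_I\lesssim P,\qquad\beta^2\sum H_I\lesssim\D .
$$
By averaging and \eqref{dec}, there is $g_I\in G$ such that
$$
g_\tau=g_I\mathbf e_{j(\tau)}(\phi_\tau,1),\qquad a_I^2\int_{I^*}\phi_\tau^2\,d\tau\lesssim P_I .
$$

Put $u^\circ(t')=\int_{I^*}a(\tau)g_I\mathbf e_{j(\tau)}K^\sharp(t'-\tau,\cdot)\,d\tau$, and $R_I=|u^\sharp-u^\circ|_*$ on the $1$-neighbourhood of $I$. Group the points $\tau$ according to $\mathbf e_{j(\tau)}$. The contributions of the groups to $u^\sharp-u^\circ$ are supported in $y$-intervals of bounded length and bounded overlap. To each group apply Lemma~\ref{maxi} with $d=s(\tau)-\tau+i\phi_\tau$. The smooth function $\Psi-\log|z|$ and the change from $e^{s(\tau)}$ to $e^\tau$ only add convolutions of $|d|$ with integrable functions. Thus, by \eqref{good},
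$$
\sum_I\|R_I\|_2^2\lesssim_\eta P+\|F\|_2^2 .
$$
\emph{We choose $t'$ so that $R_I(t')\lesssim\mathcal MR_I(t)$.} This is possible for almost every $t\in I$.

The function $\sup_y|K^\sharp(s,y)|$ has squared $L^2$ norm $O(\beta^2\eta)$, and $u_0^\sharp$ has Lipschitz constant $O(1)$. Hence
\begin{multline*}
|u^\circ(t')-a(t)g_tu_0^\sharp|_*^2\lesssim a_I^2\phi_t^2\\
+\beta^2\eta\int_{I^*}\big(a_I^2\,1_{\mathbf e_{j(\tau)}\ne\mathbf e_{j(t)}}+(a(\tau)-a(t))^2\big)\,d\tau .
\end{multline*}
The indicator is $\lesssim\bar D(g_\tau/g_t)+\phi_\tau^2+\phi_t^2$. So the integral of $|r^\sharp|_*^2$ over the good intervals is at most
\begin{equation}\label{sharp}
O(\eta)\D+O_{\eta,\lambda}(1)\big(P+\|n'\|_2^2\big).
\end{equation}

For the linear term, put $V(s,g)=\langle h,gK^\sharp(s,\cdot)\rangle$ and $V(s)=\langle h,K^\sharp(s,\cdot)\rangle$. Both are $O(\beta\eta)$ and vanish for $|s|\ge\eta$. We claim that
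\begin{equation}\label{V}
V(s,g)\le V(s)+O(\eta)\big(\beta^2\bar D(g)+D_{x_0}(g)\big).
\end{equation}
Write $g$ as in \eqref{dec}. The claim is trivial if $|\phi|>1/10$, and also if $j\ne0$ and $|b|>\pi/4$. Two cases remain.
\begin{itemize}
\item If $j\ne0$ and $|b|\le\pi/4$, then $(-1)^jh=1$ within distance $\pi/4$ of $\pi j/x_0$. Hence $V(s,g)=V(s)$.
\item If $j=0$, then either $b>0$ and $h=1$ on $[-1,1]$, or $b<0$ and both $h$ and $K^\sharp(s,\cdot)$ are even and non-increasing in $|y|$ on $[-1,1]$. Hence $V(s,g)\le V(s)$.
\end{itemize}

Put $H=V*\bar\mu$. By \eqref{V},
$$
a\langle h,r^\sharp\rangle\le a\big(H(t)-\hat V(0)a\big)+a|H(t')-H(t)|+Z(t),
$$
where $\int_IZ\lesssim\eta(\beta^2H_I+P_I)$. The derivative $V'$ has total variation $O_\eta(1)$, since its singular part is a combination of functions $e^{-s}\arctan(X/s)$ and smoother terms. Thus $|\hat V|\lesssim_\eta|\zeta|^{-2}$ and $\|H'\|_2\lesssim_\eta\|n'\|_2$. It follows that
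$$
a|H(t')-H(t)|\lesssim|n'|\,\mathcal MH'(t)
$$
has integral $O_\eta(\|n'\|_2^2)$. Also,
$$
\Big|\re\hat V(\xi)-\frac{\hat V(0)\lambda^2}{\lambda^2+\xi^2}\Big|\lesssim_{\eta,\lambda}\frac{\xi^2}{|\zeta|^4},
$$
so that $\int_\R a(H-\hat V(0)a)=O_{\eta,\lambda}(\|n'\|_2^2)$. A bad interval contributes $O_\lambda(a_I^2)$ to this last integral. Hence the linear term is also bounded by \eqref{sharp}.

\medskip\noindent\textbf{Final conclusion.}
Multiply the hypothesis at $t'$ by $a(t)$, use $\mathcal R(t')\le e\mathcal R(t)$, and integrate. By \eqref{lower}, \eqref{upper}, \eqref{flat}, \eqref{sharp} and $P\lesssim\D/\rho$,
\begin{multline*}
(\Lambda'-\Lambda)\|a\|_2^2+\big(\tfrac18\lambda^{3/2}\Lambda-O_{\eta,\lambda}(1)\big)\|n'\|_2^2\\
+\big(\tfrac12c_0-O(\eta)-O_\eta(\lambda)-o(1)\big)\D\le e\|a\|_2\|\mathcal R\|_2 .
\end{multline*}
Fix $\eta$ and then $\lambda$ small. Since $\Lambda\ge\rho$, the coefficients of $\|n'\|_2^2$ and $\D$ are positive once $\rho$ exceeds an absolute constant $\rho_0$. Thus $\|a\|_2\le e\|\mathcal R\|_2/(\Lambda'-\Lambda)$. As $n\lesssim a/\lambda$, the proof is complete.\hfill$\Box$

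\section{Proof of Theorem~\ref{main}}\label{proofmain}

In this section, positive constants $c,C$ may depend on $\rho$ and on $\Lambda'$ below. Suppose that $\mathcal K(f)<k(\rho)$, so that $\rho$ is not an integer. There are P\'olya peaks of order $\rho$ \cite{DS}, that is, sequences $r_j\to\infty$ and $\eps_j\to0$ with
$$
T(rr_j,f)\le(1+\eps_j)r^\rho T(r_j,f),\qquad\eps_j\le r\le1/\eps_j .
$$
Put
$$
U(t,y)=\frac{\sin b}\pi\,\frac{\log|f(r_je^{(t+iy)/\rho})|}{e^tT(r_j,f)},\qquad
N^*(t)=\frac{\rho N(r_je^{t/\rho})}{e^tT(r_j,f)} .
$$
We have $m(r,f)+m(r,1/f)=2T(r,f)-N(r)+O(1)$ and $\Lambda=2\beta(2/k(\rho)-1)$. So there is $\Lambda'>\Lambda$ such that, for any fixed $R$ and all large $j$,
$$
\Lambda'N^*(t)\le\|U(t)\|_1\le C\quad(|t|\le R+1),\qquad\|U(0)\|_1\ge c .
$$

For each zero or pole $r_je^{(s+i\phi)/\rho}$ with $|s|\le R$, counted with multiplicity, put the mass $e^{-s}/T(r_j,f)$ at $(s,(\phi,1))$ or $(s,(\phi,-1))$, respectively. Call this measure $\mu^*$, and define $u^*,n^*$ by \eqref{un}. The bound for $N^*$ shows that each unit interval carries mass at most $C$. Also $n^*\le N^*$ and $\|K(s,\cdot)\|_1\le Ce^{-c|s|}$. Hence $n^*$ and $\|u^*(t)\|_1$ are at most $C$ on $\R$.

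The function $e^t(U-u^*)$ is harmonic for $|t|<R$. The Fourier coefficients of $U-u^*$ are therefore combinations of $e^{(\pm x-1)t}$, or of $e^{-t}$ and $te^{-t}$ when $x=0$. None of these exponents vanishes, since $\rho$ is not an integer. It follows that $\|U(t)-u^*(t)\|_1\le Ce^{-c(R-|t|)}$ for $|t|\le R$. Thus
$$
\Lambda'n^*(t)\le\|u^*(t)\|_1+C\min\{1,e^{-c(R-|t|)}\},\qquad t\in\R .
$$

Let $\eps>0$ be small, and put $\mu=e^{-\eps|s|}\mu^*$. By the exponential decay of the kernels, $u$ and $n$ differ from $e^{-\eps|t|}u^*$ and $e^{-\eps|t|}n^*$ by at most $C\eps e^{-\eps|t|}$, the first in $L^1(\T)$. If $R$ is large in terms of $\eps$, we obtain
$$
\Lambda'n(t)\le\|u(t)\|_1+C\eps e^{-\eps|t|/2},\qquad\|u(0)\|_1\ge c .
$$
Theorem~\ref{pot} gives $\|n\|_2\le C\eps^{1/2}$. On the other hand,
$$
c\le\|u(0)\|_1\le C\int e^{-c|s|}\,d\bar\mu(s)\le C\int e^{-c|t|}n(t)\,dt\le C\|n\|_2 .
$$
This is a contradiction for small $\eps$.\hfill$\Box$

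\bigskip\noindent\emph{Proof of Corollary~\ref{cor}.}
We always have $\delta(0,f)+\delta(\infty,f)\le2-\mathcal K(f)$, and a M\"obius transformation moves any two values to $0$ and $\infty$. If $f$ is entire of finite order, then $f'$ has the same order and $\sum_{c\in\mathbb C}\delta(c,f)\le\delta(0,f')$; see \cite[Chapter 4]{Hayman}. Theorem~\ref{main}, applied to $f'$, gives $\delta(0,f')\le1-k(\rho)$. The solution in \cite{GHW} is $L_\rho$, for which $\delta(0,L_\rho)=1-k(\rho)$.\hfill$\Box$

\end{document}
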